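\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\CP{{\mathbb C\mathbb P^2}}
\def\CPb{{\overline{\mathbb C\mathbb P^2}}}
\DeclareMathOperator{\SW}{SW}

\title{Exotic canonical polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many pairwise non-diffeomorphic symplectic 4-manifolds with $[\omega]=K$ in one simply-connected homeomorphism type. Hence the finiteness theorem for surfaces of general type has no symplectic version. This happens whenever $\chi\geq 4$ and $\chi/2\leq K^2\leq 2\chi-3$, for instance in the homeomorphism types of the double octic and the quintic. We also realize $K^2=\lceil \chi/2\rceil-1$, the lowest value allowed by the superconformal simple type conjecture. All the examples are rational blowdowns.
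\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $(Y,\omega)$ be a closed symplectic 4-manifold with canonical class $K_Y$, and let $\chi(Y)$ be one quarter of the sum of its Euler number and its signature. We say that $Y$ is \textit{canonically polarized} (or negatively monotone) if $[\omega]=K_Y$ in $H^2(Y,\R)$. Such a $Y$ is minimal, and $K_Y^2>0$. Every minimal complex surface of general type has a canonical polarization \cite{Cat09}. Two basic facts govern these surfaces: they satisfy Noether's inequality $K^2\geq 2\chi-6$, and for fixed $\chi$ and $K^2$ they form finitely many diffeomorphism types \cite{Gie77}. Both fail for arbitrary minimal symplectic 4-manifolds with $K^2>0$ (see e.g. \cite{Gom95}, \cite{FS98}). But the infinite families given by knot surgery depend on a symplectic torus $T$ with $T^2=0$. Then $K\cdot T=0$, which cannot happen when $[\omega]=K$.

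The condition $[\omega]=K$ does restore some boundedness. Evans and Smith \cite{ES20} prove that a canonically polarized $Y$ with $b^+>1$ contains only finitely many of the symplectic rational homology balls $B_{p,q}$, with a bound in terms of $K_Y^2$, and they point out that this is false for other symplectic classes. This leads to the question: \textit{Are there only finitely many diffeomorphism types of simply-connected canonically polarized symplectic 4-manifolds with given $\chi$ and $K^2$?} To our knowledge it has been open. We show that the answer is no, already for $K^2=2$.

\begin{theorem}\label{main}
Let $\chi,c$ be integers with $\chi\geq 4$ and $\chi/2\leq c\leq 2\chi-3$. There are infinitely many pairwise non-diffeomorphic canonically polarized symplectic 4-manifolds homeomorphic to $(2\chi-1)\CP\#(10\chi-c-1)\CPb$.
\end{theorem}

These manifolds have $K^2=c$. The pair $(\chi,c)=(4,2)$ gives the homeomorphism type of a double plane branched along an octic, and $(5,5)$ gives that of a quintic surface. We can go one step lower if we only ask for existence.

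\begin{theorem}\label{line}
For each $\chi\geq 3$ there is a simply-connected canonically polarized symplectic 4-manifold $Y$ with $\chi(Y)=\chi$ and $K_Y^2=\lceil\chi/2\rceil-1$.
\end{theorem}

Thus every lattice point with $\chi/2-1\leq K^2<2\chi-6$ occurs. In Proposition \ref{noether} we check that a simply-connected canonically polarized manifold of superconformal simple type satisfies $K^2\geq \chi/2-1$. Mari\~no, Moore and Peradze \cite{MMP99} conjecture that this hypothesis always holds, and Feehan and Leness \cite{FL19} prove it assuming a gluing hypothesis for $SO(3)$ monopoles. Under that assumption our list is the complete geography below the Noether line. This optimality is the only conditional statement in the paper.

The closest earlier construction is due to Fintushel and Stern \cite{FS01} (see also \cite{McD97}, \cite{Vid06}, and \cite{FPS02} for the range $K^2\geq\chi-3$). They sum elliptic surfaces along fibers and rim tori and then perform rational blowdowns. For even $\chi$ this gives minimal symplectic manifolds with the invariants of Theorem \ref{line}, and we follow their pattern of sums. The new points are the control of the class $[\omega]$, and a surgery which keeps that control while making the Seiberg--Witten invariants arbitrarily large.

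For the resolution of a projective surface with Wahl singularities and ample canonical class, Reyes and Urz\'ua \cite[Theorem 2.3, Remark 2.4]{RU22} polarize the rational blowdown by choosing an ample class which differs from a multiple of $K$ by exceptional curves. Those surfaces are bounded by Alexeev's theorem \cite{Ale94}, so they cannot give Theorem \ref{main}. We use the same choice of class on non-complex manifolds, with symplectic inflation in place of the Nakai--Moishezon criterion. This requires a configuration of spheres and tori which carries $[\omega]$ and $K$. We call it \textit{polarizing} (Definition \ref{conf}), and we prove the following in Section \ref{s2}.

\begin{theorem}\label{crit}
Let $X$ be a symplectic 4-manifold with a polarizing configuration whose $r$ spheres all have self-intersection $-4$. Then the rational blowdown $Y$ of these spheres admits a canonical polarization, with $\chi(Y)=\chi(X)$ and $K_Y^2=r$.
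\end{theorem}

Section \ref{s3} collects what we need on Seiberg--Witten invariants. In Section \ref{s4} we find polarizing configurations in elliptic surfaces. The one in $E(4)$ contains two Lagrangian tori lying over figure-eight curves in the base, and in Section \ref{s5} we compute the effect of Luttinger surgery on them. Section \ref{s6} finishes the proofs.

\tableofcontents

\section{Polarizing configurations and rational blowdowns}\label{s2}

All surfaces in a 4-manifold are closed, connected and embedded, unless we say otherwise. We use the same symbol for an oriented surface, its homology class, and the Poincar\'e dual class. Spans are taken over $\R$.

\begin{definition}\label{conf}
A \textit{polarizing configuration} in a closed symplectic 4-manifold $(X,\omega)$ is a finite collection of symplectic spheres $S_j$ with $S_j^2<0$, symplectic tori $T_i$ with $T_i^2=0$, and Lagrangian tori $L_l$, such that:
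\begin{enumerate}
\item Each $S_j$ meets exactly one $T_i$, transversally and positively, possibly at several points. Each $T_i$ meets some $S_j$. There are no other intersections.
\item The class $[\omega]$ is in the span of the $S_j$, $T_i$, $L_l$.
\item The class $K_X$ is in the span of the $T_i$, $L_l$.
\end{enumerate}
\end{definition}

Let $Z\subset X$ be a compact subpolyhedron. By duality, a class in $H^2(X,\R)$ vanishes on $X\setminus Z$ if and only if it comes from $H_2(Z,\R)$. So (2) says that $\omega$ is exact away from the configuration, and (3) says that the real class $K_X$ vanishes away from its tori.

We recall that if symplectic surfaces $C,C'$ meet transversally and positively, then a small isotopy of $C'$ through symplectic surfaces makes it agree, near $C$, with fibers of a standard symplectic tubular neighborhood of $C$ (see \cite[Lemma 2.3]{Gom95}). We will make these isotopies without comment. Part (b) of the next lemma is the inflation of Lalonde--McDuff \cite{LM96} and Li--Usher \cite{LU06}.

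\begin{lemma}\label{infl}
Let $C\subset X$ be a surface and $a\in\R$. Assume that either
\begin{itemize}
\item[(a)] $C$ is a Lagrangian torus, or
\item[(b)] $C$ is symplectic, $C^2\leq 0$, $a\geq 0$, and $([\omega]+aC)\cdot C>0$.
\end{itemize}
Then $\omega$ can be deformed through symplectic forms, in an arbitrarily small neighborhood of $C$, to a form in the class $[\omega]+aC$. In case (b), $C$ stays symplectic, and so do any given disjoint symplectic surfaces which meet $C$ transversally and positively.
\end{lemma}

\begin{proof}
(a) In a Weinstein neighborhood we have $\omega=dx_1\wedge dy_1+dx_2\wedge dy_2$ and $C=\{y=0\}$. The class $aC$ is represented by a form $\kappa=f(y)\,dy_1\wedge dy_2$ with small support, and $(\omega+t\kappa)^2=\omega^2$ for all $t$.

(b) Let $A$ be the area of $C$. A neighborhood of $C$ is a disk bundle with $\omega=\sigma+d(h\vartheta)$. Here $\sigma$ is the pull-back of $\omega|_C$, the function $h$ is $\pi$ times the squared radius, and $\vartheta$ is a connection form of period $1$ with $d\vartheta=-(C^2/A)\sigma$. Take a nondecreasing function $g(h)$ equal to $h-1$ near $0$ and to $0$ for $h\geq\epsilon$. Then $d(g\vartheta)$ is a smooth form in the class $C$, and
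$$\omega+t\,d(g\vartheta)=\Big(1-\frac{(h+tg)\,C^2}{A}\Big)\sigma+(1+tg')\,dh\wedge\vartheta .$$
For $0\leq t\leq a$ the first coefficient is at least $1+aC^2/A>0$, and the second is positive. So these forms are symplectic, and they are positive on $C$ and on the fibers.
\end{proof}

\begin{proposition}\label{nakai}
Given a polarizing configuration, let $H=\sum a_jS_j+\sum b_iT_i+\sum c_lL_l$, where $a_j>0$, $b_i>0$, and $H\cdot S_j>0$ for all $i,j$. Then $\omega$ can be deformed to a symplectic form in the class $H$ for which the configuration is still polarizing.
\end{proposition}

\begin{proof}
By (2), for $N\gg0$ we can write $NH-[\omega]=\sum a'_jS_j+\sum b'_iT_i+\sum c'_lL_l$ with all $a'_j,b'_i$ positive. We add these terms to $\omega$ one at a time with Lemma \ref{infl}, leaving the spheres for the end. The spheres are disjoint, so the inequality needed at $S_j$ is $NH\cdot S_j>0$. Finally we divide by $N$. The canonical class is constant along the deformation.
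\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Write $K_X=\sum b_iT_i+\sum c_lL_l$. If $S_j$ meets $T_i$, then adjunction gives $2=K_X\cdot S_j=b_i\,(T_i\cdot S_j)$. Hence every $b_i$ is positive. The class
$$H=K_X+\frac14\sum_j S_j$$
satisfies $H\cdot S_j=1$, so by Proposition \ref{nakai} we may assume $[\omega]=H$.

The symplectic rational blowdown \cite{Gom95}, \cite{Sym98} replaces a small neighborhood of each $S_j$ by a rational homology ball, namely the complement of a neighborhood of a conic in $\CP$. The form does not change on the remaining part $U$. On $U$ we have $[\omega_Y]=H=K_X=K_Y$, and the restriction $H^2(Y,\R)\to H^2(U,\R)$ is injective. Therefore $[\omega_Y]=K_Y$. By (3) we have $K_X^2=0$, and each blowdown preserves $\chi$ and adds $1$ to $K^2$.
\end{proof}

We will use three operations on polarizing configurations.

\begin{proposition}\label{ops}
Let $X$ have a polarizing configuration.
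\begin{itemize}
\item[(a)] After a Luttinger surgery on one of the $L_l$, the configuration is polarizing if we replace $L_l$ by the core of the surgery.
\item[(b)] Any $T_i$ can be replaced by a nearby symplectic torus in the class $2T_i$.
\item[(c)] Let $T$ be one of the $T_i$, and assume it meets the spheres at $k$ points in total. Let $X'$ have a polarizing configuration with a symplectic torus $T'$ that meets $k$ spheres, once each. Then, after deforming the forms, some symplectic sum $X\#_{T=T'}X'$ has a polarizing configuration. Its spheres are those of $X$ and $X'$, joined by connected sum at the $k$ pairs of points, so that self-intersections add. Its symplectic tori are those of $X$ and $X'$, with $T$ and $T'$ replaced by one parallel copy.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The surgery changes $(X,\omega)$ only near $L_l$, and its core is Lagrangian \cite{ADK03}. Conditions (2) and (3) only concern the complement.

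(b) A neighborhood of $T_i$ is $\R^2/\Z^2\times D^2$ with a product form, and the spheres meet it in disks $\{p\}\times D^2$. We take the torus $\{(x_1,x_2,w): w^2=\epsilon e^{2\pi i x_2}\}$. It is a connected double cover of $T_i$, and the area form of $D^2$ vanishes on it. So it is symplectic, and it meets each disk at two positive points.

(c) By Proposition \ref{nakai} we may assume $[\omega]=\sum S_j+b\sum T_i$ with $b$ large, and likewise on $X'$. Then $T$ and $T'$ both have area $k$. Identify them by an area-preserving map which matches the $k$ points, and form the sum \cite{Gom95} using product neighborhoods as in (b). The result contains a neck $T\times A$ with a product form, where $A$ is an annulus, and the joined spheres cross it in annuli $\{p\}\times A$.

Let $m_1,m_2$ be disjoint core circles of $A$, and let $q\in A$ be a point off them. Let $e_1,e_2\subset T$ be simple closed curves which generate $H_1(T)$ and miss the $k$ points. We add to the configuration the symplectic torus $T\times\{q\}$ and the Lagrangian tori $e_1\times m_1$, $e_2\times m_2$. They are disjoint, and they span $H_2(T\times m_1)$. Condition (1) is clear. If we remove $T\times m_1$ and the remaining old tori from the sum, we get two open sets which embed symplectically in $X$ and $X'$, away from their tori. The canonical class vanishes there, and so does the symplectic class minus the sum of all the spheres. This proves (2) and (3).
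\end{proof}

\section{Seiberg--Witten invariants and geography}\label{s3}

For a closed simply-connected 4-manifold $X$ with odd $b^+>1$, we write $\SW_X=\sum_B\SW_X(B)e^B$, where $B$ runs over the characteristic classes in $H_2(X,\Z)$. The sum is finite, and
$$\|\SW_X\|:=\sum_B|\SW_X(B)|$$
is an invariant of the oriented diffeomorphism type. One says that $X$ has \textit{superconformal simple type} \cite{MMP99}, \cite{FL19} if, for $w$ characteristic, the function
$$h\mapsto\sum_B(-1)^{(w^2+w\cdot B)/2}\SW_X(B)\,e^{B\cdot h}$$
vanishes at $h=0$ to order at least $\chi(X)-c_1^2(X)-2$.

\begin{proposition}\label{noether}
Let $Y$ be simply-connected and canonically polarized, with $b^+>1$. If $Y$ has superconformal simple type, then $K_Y^2\geq\chi(Y)/2-1$.
\end{proposition}

\begin{proof}
Put $c=K_Y^2$. By Taubes \cite{Tau94}, \cite{Tau95}, the classes $\pm K_Y$ have invariant $\pm1$, and any other basic class satisfies $|B\cdot K_Y|<c$. Also $B\cdot K_Y\equiv c \pmod 2$. So at $h=tK_Y$ the function above equals $e^{-ct}p(e^{2t})$ for a polynomial $p$ of degree exactly $c$. Its order of vanishing is at most $c$, and therefore $\chi(Y)-c-2\leq c$.
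\end{proof}

This proposition is not used in the rest of the paper. For the constructions we need two known formulas.

\textit{Gluing along 3-tori} (Taubes \cite{Tau01}; see also \cite{FS98}). Let $V$ be a compact 4-manifold bounded by 3-tori, with a real class $\varpi$ of degree two which is nonzero on each of them. Then $V$ has a relative invariant $\SW_V$, which is a series in $H_2(V)$ with finitely many terms below each value of $\varpi$. If $X$ is cut along disjoint separating 3-tori on which some $\varpi\in H^2(X,\R)$ is nonzero, then $\SW_X$ is, up to sign, the product of the images of the invariants of the pieces. Up to sign, the invariant of $T\times D^2$ is $(e^T-e^{-T})^{-1}$, and that of the complement of a fiber in the rational elliptic surface $E(1)$ is $1$. If $M$ is a 3-manifold bounded by tori with $b_1(M)\geq2$, then the invariant of $S^1\times M$, with homology taken modulo torsion, is the symmetrized Alexander polynomial $\Delta_M$, where $\alpha\in H_1(M)$ is replaced by $e^{2\,S^1\times\alpha}$ (Meng--Taubes \cite{MT96}).

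\textit{Rational blowdown} (Fintushel--Stern \cite[Section 8]{FS97}). Let $Y$ be the rational blowdown of a $(-4)$-sphere $S\subset X$ with simply-connected complement. If $B$ is characteristic and $B\cdot S=\pm2$, then $B|_{X\setminus S}$ extends to a characteristic class $\bar B$ on $Y$, and $\SW_Y(\bar B)=\pm\SW_X(B)$.

When $X$ has a polarizing configuration, we attach a variable $z_j$ to each sphere and define
$$\Phi_X:=\sum_B\SW_X(B)\prod_j z_j^{B\cdot S_j}.$$

\begin{lemma}\label{phi}
Let $X$ be as above.
\begin{itemize}
\item[(a)] Let $Z=X\#_{T=T'}X'$ be as in Proposition \ref{ops}(c), where a joined sphere keeps the variable of its part in $X$. Put $w=\prod z_j^{T\cdot S_j}$. If $X'$ is a K3 surface, then $\Phi_Z=\pm(w-w^{-1})^2\Phi_X$. If $X'=E(1)$ and $T'$ is a fiber, then $\Phi_Z=\pm(w-w^{-1})\Phi_X$. In both cases $Z$ is simply-connected.
\item[(b)] Assume that all $S_j^2=-4$ and that $X\setminus\bigcup S_j$ is simply-connected. Then the rational blowdown $Y$ is simply-connected with odd intersection form, and $\|\SW_Y\|$ is at least the absolute value of the coefficient in $\Phi_X$ of any monomial $\prod_j z_j^{\pm2}$.
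\end{itemize}
\end{lemma}

\begin{proof}
(a) A sphere meets $T'$ once, so $X'\setminus T'$ is simply-connected. Hence $\pi_1(Z)$ is a quotient of $\pi_1(X)$. We apply the gluing formula to $X$, $X'$ and $Z$, with $\varpi$ the sum of the spheres. The relative invariant of $X\setminus T$ has image $\pm(e^T-e^{-T})\SW_X$ in $X$. A class in $X\setminus T$ has the same intersection numbers with the spheres of $X$ and of $Z$. So this piece contributes $\pm(w-w^{-1})\Phi_X$ to $\Phi_Z$. In the same way the other piece contributes $\pm(w-w^{-1})$ for a K3 surface, whose invariant is $1$. For $E(1)$ it contributes $\pm1$.

(b) Each rational ball is a disk bundle over $\R\mathbb P^2$ with odd Euler number. So it is not spin, and its fundamental group is generated by loops on its boundary. This gives the first claim. A class $B$ is determined by its restriction to $X\setminus\bigcup S_j$ and the numbers $B\cdot S_j$. Hence the classes contributing to the given monomial descend to distinct classes on $Y$, with the same invariants up to sign.
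\end{proof}

\section{Polarizing configurations in elliptic surfaces}\label{s4}

Let $\pi\colon E\to S^2$ be a genus one Lefschetz fibration with $12m$ singular fibers, each irreducible with one node. It is isomorphic to the elliptic surface $E(m)$, which has $\chi=m$, and its sections have self-intersection $-m$ \cite[Chapter 8]{GS99}. Let $F$ be a smooth fiber. We call a closed 2-form $\eta$ on $E$ \textit{fibered} if it is positive on the fibers, and it is the standard K\"ahler form near each critical point, in coordinates where $\pi=z_1^2+z_2^2$.

We use the Gompf--Thurston construction \cite[Theorem 10.2.18 and its proof]{GS99}. Every class $\zeta$ with $\zeta\cdot F>0$ contains a fibered form. For any fibered $\eta$ and $t\gg0$, the form
\begin{equation}\label{thurston}
\omega=\eta+t\,\pi^*\omega_{S^2}
\end{equation}
is symplectic, it makes finitely many given sections symplectic, and its canonical class is $(m-2)F$.

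The surface $E(1)$ is the blow-up of $\CP$ at the base points of a pencil of cubics, so it has nine disjoint sections. For $1\leq k\leq8$, take $k$ of them and one fiber, and let $\zeta$ be the sum of the sections. This is a polarizing configuration, and the same holds in the fiber sum $E(2)$ of two copies. We call these the \textit{plain configurations}. The complement of the $k$ sections in $E(1)$ is simply-connected, and the meridian of $F$ bounds a disk in an unused section. Therefore
\begin{equation}\label{pi1}
\pi_1\big(E(1)\setminus(F\cup S_1\cup\dots\cup S_k)\big)=1 \qquad (k\leq 8).
\end{equation}

We now make some sections wind around the others. Let $\T=\R/\Z$, and let $(\theta,\phi)$ be oriented coordinates on the fiber $\T^2$. Fix $k_1,k_2\geq1$ with $k=k_1+k_2\leq8$, and distinct numbers $\theta_1,\dots,\theta_k$. We take $k_1$ of them in $(1/2,1)$, and call those indices \textit{of the first kind}. The other $k_2$ lie in $(0,1/2)$, and are \textit{of the second kind}.

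\begin{lemma}\label{cap}
For each $\varepsilon=\pm1$ there is a Lefschetz fibration $C\to D^2$, isomorphic to $E(1)$ minus a neighborhood of a fiber, with $k$ disjoint sections and a trivialization over a collar of $\partial D^2$, such that the following hold. Here $\psi\in\T$ is the angle on the collar.
\begin{itemize}
\item[(a)] Over the collar, the sections are $(\theta_j,0)$ for $j$ of the first kind, and $(\theta_j,\varepsilon\psi)$ for $j$ of the second kind.
\item[(b)] There is a Lefschetz thimble which misses the sections and equals $\{\psi=0,\ \phi=1/4\}$ over the collar.
\item[(c)] The complement of the sections in $C$ is simply-connected.
\end{itemize}
\end{lemma}

\begin{proof}
The fibration $E(1)$ with $k$ sections gives a relation $t_{v_1}\cdots t_{v_{12}}=1$ between Dehn twists on a torus with $k$ marked points. By perturbing a pencil which contains a cuspidal cubic, we may assume that $v_1$ and $v_2$ meet transversally at one point. The complement of $v_1\cup v_2$ is a disk. So we can choose coordinates in which the marked points are the $(\theta_j,0)$, the curve $v_2$ is $\{\phi=1/4\}$, and $v_1$ is whichever we like of $\{\theta=0\}$ and $\{\theta=1/2\}$. Let $v_1'$ be the other one.

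Let $C$ be the fibration with sections whose vanishing cycles are $v_1',v_2,\dots,v_{12}$. The curves $v_1,v_1'$ are isotopic once we forget the marked points, so $C$ is the complement of a fiber in $E(1)$. The monodromy along $\partial D^2$ is $t_{v_1'}t_{v_1}^{-1}$. This map pushes the marked points in the annulus $0<\theta<1/2$ once around the $\phi$-circle, in a direction which depends on our choice of $v_1$. This gives (a), and the thimble of $v_2$ gives (b).

Let $G$ be the fundamental group of the punctured fiber modulo $v_2,\dots,v_{12}$. It surjects onto the group in (c). The twists $t_{v_2},\dots,t_{v_{12}}$ do not change the conjugacy class in $G$ of any loop, and by the relation neither does $t_{v_1}$. Since $t_{v_1}(v_2)$ is conjugate to $v_2v_1^{\pm1}$, we get $v_1=1$ in $G$. Hence $G$ is the trivial group in \eqref{pi1}.
\end{proof}

We call $C$ a \textit{cap}. Let $P$ be a sphere with $m$ holes, and let $u\colon P\to\T$ be a smooth map which is an angular coordinate on a collar of each boundary circle. We attach $m$ caps to $P\times\T^2$, with the signs for which $u=\varepsilon\psi$, and we extend $u$ to their collars by this formula. We obtain $E(m)$ with disjoint sections $S_1,\dots,S_k$. Over $P$ and the collars they are
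$$S_j=\{\theta=\theta_j,\ \phi=0\}\qquad\text{or}\qquad S_j=\{\theta=\theta_j,\ \phi=u\},$$
according to the kind of $j$. There they are dual to $d\theta\wedge d\phi$ and $d\theta\wedge(d\phi-du)$ respectively. Let $\zeta$ be the sum of the $S_j$, with weight $1/(2k_i)$ on those of kind $i$.

\begin{lemma}\label{form}
The class $\zeta$ contains a fibered form $\eta$ which equals
$$\eta_0=d\theta\wedge\big(d\phi-\tfrac12du\big)$$
over a neighborhood $P'$ of $P$.
\end{lemma}

\begin{proof}
Let $\eta_1$ be any fibered form in $\zeta$. Over $P$ and the collars we have $\eta_0-\eta_1=d\beta$. Let $f\colon S^2\to[0,1]$ be supported there and equal to $1$ near $P$, and put $\eta=\eta_1+d((f\circ\pi)\beta)$. On each fiber $\eta$ is a convex combination of $\eta_0$ and $\eta_1$.
\end{proof}

\begin{proposition}\label{k3}
For $k_1,k_2\geq1$ with $k_1+k_2\leq8$, the K3 surface $E(2)$ has a polarizing configuration with $k_1+k_2$ spheres of self-intersection $-2$ and two symplectic tori $T_1,T_2$, where $T_i$ meets $k_i$ spheres, once each.
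\end{proposition}

\begin{proof}
Take $P=[0,1]\times\T$ with coordinates $(r,u)$, and take $\omega$ as in \eqref{thurston} with $\eta$ from Lemma \ref{form}. Let
$$T_1=\{r=1/3,\ \phi=u+1/2\},\qquad T_2=\{r=2/3,\ \phi=1/2\}.$$
These tori are disjoint and have square zero. The form $\omega$ restricts to $\frac12d\theta\wedge du$ on $T_1$, and to $-\frac12d\theta\wedge du$ on $T_2$, so they are symplectic. The periods of $(d\theta\wedge d\phi,\ d\theta\wedge du,\ d\phi\wedge du)$ are $(1,1,0)$ on $T_1$ and $(0,-1,0)$ on $T_2$. Hence $T_1+T_2=F$. The torus $T_i$ meets each section of kind $i$ transversally at one point, which is positive by these periods, and it misses the other sections. Finally, $[\omega]$ is in the span of $\zeta$ and $F$, and $K=0$.
\end{proof}

For $m=4$ we make a specific choice. Consider the pair of pants
$$Q=\{z\in\C:\ 1/2\leq|z^2-1|\leq2\},\qquad u=\frac1{2\pi}\arg(z^2-1).$$
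It has two inner boundary circles $\partial_\pm$ around $\pm1$, where $u$ has degree $1$, and an outer one $\partial_\infty$, where $u$ has degree $2$. Let $P$ be the double of $Q$ along $\partial_\infty$, formed with the collar whose lines are level sets of $u$. We extend $u$ to $P$ by symmetry.

The lemniscate $\Gamma=\{|z^2-1|=1\}\subset Q$ is an immersed circle with one node, at $z=0$, and $u(0)=1/2$. As we travel along it, $u$ increases by $1$ on one lobe and decreases by $1$ on the other. So $u$ lifts to a real function $\tilde u$ on this circle with values in $[1/2,3/2]$, and the extreme values are taken at the two passages through the node. We define
$$\gamma=\{(z,\phi):\ z\in\Gamma,\ \phi=\tilde u/2\}\ \subset\ M:=Q\times\T .$$
This curve is embedded, because it passes over the node at $\phi=1/4$ and at $\phi=3/4$. On $\gamma$ we have $\phi=\tilde u-\phi\in[1/4,3/4]$, so $\gamma$ misses the two pairs of pants
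$$A_1=\{\phi=0\},\qquad A_2=\{\phi=u\}$$
in $M$. Let $L\subset E(4)$ be the product of $\gamma$ with the $\theta$-circle, and let $L'$ be its copy over the other half of $P$.

\begin{proposition}\label{e4}
For a suitable symplectic form on $E(4)$, the $(-4)$-spheres $S_1,\dots,S_k$, a fiber $F$, and the Lagrangian tori $L,L'$ form a polarizing configuration. After a small deformation of the form, it can be enlarged to a polarizing configuration by adding a $(-2)$-sphere $S_0$ and a symplectic torus $R$ which meet once. Both $S_0$ and $R$ miss two of the four caps, and $S_0\cap(P\times\T^2)$ is the product of an arc with the $\theta$-circle.
\end{proposition}

\begin{proof}
The tori $L,L'$ miss the sections, since $\gamma$ misses $A_1\cup A_2$. They lie over curves in $P$, and $d\phi-\frac12du$ vanishes on them. So they are Lagrangian for \eqref{thurston}, for any $\eta$ as in Lemma \ref{form}. Since $K=2F$, this proves the first claim.

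Let $\delta\subset P$ be the double of the real segment $[\sqrt{3/2},\sqrt3]\subset Q$. We have $u=0$ on $\delta$. The annulus $\delta\times\{\phi=1/4\}$ and two thimbles from Lemma \ref{cap}(b) form a sphere $S_0$ which misses the sections. It also misses $L$ and $L'$, because the segment meets $\Gamma$ only at $z=\sqrt2$, where $\gamma$ has $\phi=1/2$. Let $\ell\subset P'\setminus P$ be a circle parallel to $\partial_+$, and let $R=\ell\times\{\theta=0\}$. This is a Lagrangian torus which misses the sections and $L\cup L'$, and meets $S_0$ transversally at one point. We choose $F$ away from $S_0\cup R\cup L\cup L'$.

We claim that $\eta$ can be chosen to vanish on $S_0$. It already vanishes on the part of $S_0$ over $P'$. It also vanishes near the two critical points, where we take the thimbles to be real planes. As $\zeta\cdot S_0=0$, we have $\eta|_{S_0}=d\beta$. Adding an exact form to $\beta$ and shrinking $P'$, we may assume that $\beta=0$ near the critical points, and that $\beta=a\,d\theta$ over $P'$ for a constant $a$. Let $f$ be a cut-off function on the base, equal to $1$ near $P$ and supported in $P'$. The form $\beta_1=\beta-af\,d\theta$ on $S_0$ is supported over two compact arcs of regular values which miss $P$. Over a thin rectangle around each arc, we trivialize $\pi$ so that $S_0$ is the product of the central line of the rectangle with a factor of the fiber. We pull $\beta_1$ back by the projection onto this product, and cut it off with a function of the transverse coordinate of the rectangle. Adding $af\,d\theta$, we get a 1-form $\tilde\beta$ on $E(4)$ which extends $\beta$. It is closed on every fiber, it vanishes near the critical points, and it equals $a\,d\theta$ over a neighborhood of $P$. So $\eta-d\tilde\beta$ is again as in Lemma \ref{form}, with a smaller $P'$ in which we place $\ell$, and it vanishes on $S_0$.

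Now $S_0$ is Lagrangian for \eqref{thurston}, since it lies over an arc. In particular $S_0^2=-2$. We finish with Gompf's perturbation \cite[Lemma 1.6]{Gom95}. Orient $S_0$ and $R$ so that $S_0\cdot R=1$. The class $S_0+3R$ has value $1$ on both. Represent it by a form $\xi$ supported near $S_0\cup R$. On each of the two surfaces, $\xi$ differs from an area form by an exact form. The surfaces are transverse, so the two primitives extend to a single 1-form with small support. Thus we may assume that $\xi$ is positive on both. For small $\epsilon>0$, the enlarged configuration is polarizing for $\omega+\epsilon\xi$.
\end{proof}

\section{Exotic $7\CP\#37\CPb$}\label{s5}

We keep the notation of Proposition \ref{e4}. The map $2\phi-u\colon M\to\T$ is a fibration. Its fiber $\Sigma=\{2\phi=u\}$ is a connected double cover of $Q$, and its monodromy $h$ is the translation $\phi\mapsto\phi+1/2$. The curve $\gamma$ lies in $\Sigma$. Let $\mu$ be its meridian, and let $\lambda$ be its push-off in $\Sigma$. For $n\in\Z$, let $M_n$ be the result of Dehn surgery on $\gamma$ with slope $\mu+n\lambda$. Equivalently, we cut $M$ along $\Sigma$ and reglue by $t_\gamma^{\pm n}$.

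The curves parallel to $\gamma$ in $\Sigma$ give Lagrangian tori parallel to $L$, so $\lambda$ is the Lagrangian push-off. Hence replacing $\T\times M$ by $\T\times M_n$ is a Luttinger surgery on $L$. Let $E_n$ be obtained from $E(4)$ by making this replacement over both halves of $P$. It has $\chi=4$, and by Proposition \ref{ops}(a) it inherits both configurations of Proposition \ref{e4}.

\begin{lemma}\label{sc}
If $n$ is even, then $E_n$ is simply-connected.
\end{lemma}

\begin{proof}
The caps are simply-connected, so it is enough to show that $\pi_1(M_n)$ is normally generated by the groups of the two tori $\partial_\pm\times\T$. Let $G$ be the quotient of $\pi_1(M\setminus\gamma)$ by these two groups.

Remove from $M\setminus\gamma$ the points over $z=0$. This set has codimension two, so the fundamental group of what remains surjects onto $\pi_1(M\setminus\gamma)$. What remains is the union of the three components of $(Q\setminus\Gamma)\times\T$ and two walls. The components are collars of the three boundary tori. Each wall is the complement of $\gamma$ in the product of an open lobe of $\Gamma$ with $\T$. So it is an open disk, and it joins an inner collar to the outer one. Hence $\pi_1(M\setminus\gamma)$ is generated by the three boundary groups, and $G$ is a quotient of $\pi_1(\partial_\infty\times\T)=\Z^2$.

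The outer boundaries of the pairs of pants $A_1,A_2\subset M\setminus\gamma$ are trivial in $G$. Their classes are $(1,0)$ and $(1,2)$, so $G$ has order at most $2$. Thus $\lambda^n=1$ in $G$, and $G/\langle\mu\lambda^n\rangle=G/\langle\mu\rangle$. This reduces the claim to $M_0=Q\times\T$, where it is clear.
\end{proof}

The surfaces $A_1,A_2$ survive in $M_n$. We co-orient them by $\partial/\partial\phi$, and for $\alpha\in H_1(M_n)$ we put $\rho(\alpha)=x^{\alpha\cdot A_1}y^{\alpha\cdot A_2}$.

\begin{lemma}\label{alex}
Up to sign and a monomial factor, $\rho(\Delta_{M_n})=1-xy\pm n(x-y)$.
\end{lemma}

\begin{proof}
We view $\rho$ as a local system of rank one over the field $\Q(x,y)$. It is trivialized away from $A_1\cup A_2$, and crossing $A_1$ or $A_2$ multiplies by $x$ or $y$. Its holonomy along the boundary circle of $\Sigma$ over $\partial_+$ is $(x/y)^{\pm1}\neq1$, so $H_0(\Sigma,\rho)=0$. As $\Sigma$ has Euler number $-2$, the space $V=H_1(\Sigma,\rho)$ has dimension $2$.

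Let $h_n\colon V\to V$ be induced by the monodromy of $M_n$ together with parallel transport. We have $b_1(M_n)\geq3$, since there are three boundary tori. So $\Delta_{M_n}$ is the Milnor torsion (see \cite{Tur01}), and the formula for the torsion of a mapping torus gives $\rho(\Delta_{M_n})=\det(1-h_n)$ up to sign and a monomial, provided that this determinant is nonzero.

The curve $\gamma$ misses $A_1\cup A_2$, so it defines a class $g\in V$. Intersection with $\gamma$ defines a linear form $I\colon V\to\Q(x,y)$, and $I(g)=0$. By the Picard--Lefschetz formula,
$$h_n(v)=h_0\big(v\pm nI(v)g\big).$$
Put $g'=h_0(g)$. A full $\phi$-circle crosses each $A_i$ once, so $h_0(g')=xy\,g$.

The curves $h(\gamma)$ and $\gamma$ meet only over $z=0$. There $A_1$ has $\phi=0$, and $A_2$ has $\phi=1/2$. One intersection comes from moving from $\phi=1/4$ to $3/4$, which crosses only $A_2$. The other comes from moving from $3/4$ to $5/4$, which crosses only $A_1$. The two branches of $\Gamma$ exchange their roles at these two points, so the signs are opposite. Therefore $I(g')=\pm(x-y)$.

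In particular $g\neq0$, and $g,g'$ form a basis of $V$. We get
$$h_n(g)=g',\qquad h_n(g')=xy\,g\pm n(x-y)\,g',$$
and so $\det(1-h_n)=1-xy\mp n(x-y)$.
\end{proof}

\begin{proposition}\label{phien}
Let $x$ (resp. $y$) be the product of the $z_j^2$ over the sections of the first (resp. second) kind. For $n$ even, and for either of the two configurations in $E_n$,
$$\Phi_{E_n}=\pm(xy)^{-1}\big(1-xy\pm n(x-y)\big)^2 .$$
In particular, the coefficient of $x/y$ is $\pm n^2$.
\end{proposition}

\begin{proof}
We cut $E_n$ into four caps and two copies of $\T\times M_n$. Each cutting 3-torus contains a fiber, so the gluing formula applies with $\varpi=S_1+\dots+S_k$. The caps contribute $\pm1$. For $\alpha\in H_1(M_n)$, the class $\T\times\alpha$ has intersection number $\alpha\cdot A_i$ with a section of kind $i$. It has intersection number zero with $S_0$, since a loop in $M_n$ can be made to miss an arc. The formula now follows from Lemma \ref{alex}. The monomial factor is fixed by the symmetry $B\mapsto-B$.
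\end{proof}

\begin{theorem}\label{first}
For each $2\leq c\leq8$ there are infinitely many pairwise non-diffeomorphic canonically polarized symplectic 4-manifolds homeomorphic to $7\CP\#(39-c)\CPb$.
\end{theorem}

\begin{proof}
Take $k=c$ and $n$ even, and let $Y_n$ be the rational blowdown of $S_1,\dots,S_k\subset E_n$. By Theorem \ref{crit}, it is canonically polarized with $\chi=4$ and $K^2=c$. By Lemma \ref{sc}, the fundamental group of the complement of the spheres is normally generated by their meridians, and these are trivial by Lemma \ref{cap}(c). So Lemma \ref{phi}(b) applies, and Freedman's theorem \cite{Fre82} gives the homeomorphism type. Proposition \ref{phien} gives $\|\SW_{Y_n}\|\geq n^2$. Diffeomorphisms between the $Y_n$ preserve orientation, because the signature is nonzero. Hence each diffeomorphism type contains only finitely many of them.
\end{proof}

\begin{remark}
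The value $K^2=2$ is the smallest for which $\|\SW_Y\|$ can be unbounded. If $Y$ is simply-connected and canonically polarized with $b^+>1$ and $K_Y^2=1$, then $B\cdot K_Y$ is odd for every basic class $B$, and Taubes' inequality forces $B=\pm K_Y$.
\end{remark}

\section{Exotic $(2\chi-1)\CP\#(10\chi-c-1)\CPb$}\label{s6}

Let $X_0$ be one of the following:
\begin{itemize}
\item[(I)] $E_n$ for $n$ even, with the enlarged configuration, and $T=R$;
\item[(II)] $E(2)$ with the plain configuration of one section, and $T=F$.
\end{itemize}
In both cases $T$ meets a single sphere, once. That sphere has self-intersection $-2$, and any other sphere has self-intersection $-4$. Choose $s\geq1$, put $d_1=1$, and choose $d_2,\dots,d_s\in\{1,2,3,4\}$. We make $s$ symplectic sums with Proposition \ref{ops}(c).

For $i=1,\dots,s-1$ we sum along $T=T_1$ with the K3 surface of Proposition \ref{k3}, where $(k_1,k_2)=(d_i,d_{i+1})$. This turns $d_i$ pairs of $(-2)$-spheres into $(-4)$-spheres. It leaves $d_{i+1}$ spheres of self-intersection $-2$. They are the ones meeting $T_2$, which becomes the new $T$. For the last sum we have two options:
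\begin{itemize}
\item[(A)] We sum along $T=F$ with $E(2)$, with the plain configuration of $d_s$ sections.
\item[(B)] We replace $T$ by a torus in the class $2T$ as in Proposition \ref{ops}(b), and we sum along it with $E(1)$, with the plain configuration of $2d_s$ sections. Each $(-2)$-sphere is then joined to two $(-1)$-spheres.
\end{itemize}
The resulting manifold $X$ has a polarizing configuration whose spheres all have self-intersection $-4$. Let $c$ be their number, and let $Y$ be their rational blowdown. The sums create $d_1+\dots+d_s$ of these spheres. They add $2s$ to $\chi$ in option (A), and $2s-1$ in option (B).

\begin{proposition}\label{chain}
The manifold $Y$ is canonically polarized with $K_Y^2=c$, and it is homeomorphic to $(2\chi-1)\CP\#(10\chi-c-1)\CPb$, where $\chi=\chi(X)$. In case (I) we have $\|\SW_Y\|\geq n^2$.
\end{proposition}

\begin{proof}
The first claim is Theorem \ref{crit}. By Lemmas \ref{sc} and \ref{phi}(a), $X$ is simply-connected. Each sphere passes, as a section, through a cap or a copy of $E(1)\setminus F$ which is contained in $X$ and meets the spheres only in sections. By Lemma \ref{cap}(c) and \eqref{pi1}, its meridian is trivial in the complement of all the spheres. So that complement is simply-connected. Lemma \ref{phi}(b) and Freedman's theorem give the homeomorphism type.

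Let $w_i$ be the product of the variables of the $d_i$ spheres created by the $i$-th sum. Lemma \ref{phi}(a) gives
$$\Phi_X=\pm\,\Phi_{X_0}\cdot\Psi\cdot\prod_{i=1}^{s-1}(w_i-w_i^{-1})^2,$$
where $\Psi=(w_s-w_s^{-1})^2$ in option (A), and $\Psi=w_s^2-w_s^{-2}$ in option (B). In case (I), each variable $z_j$ appears in exactly one of $x,y,w_1,\dots,w_s$. So the monomial $xy^{-1}w_1^2\cdots w_s^2$ has the form $\prod z_j^{\pm2}$, and by Proposition \ref{phien} its coefficient is $\pm n^2$. We conclude by Lemma \ref{phi}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $\chi=4$ is contained in Theorem \ref{first}. For $\chi\geq5$ we use case (I) with $s=\lceil\chi/2\rceil-2$, taking option (A) if $\chi$ is even and option (B) if $\chi$ is odd. Then $\chi(Y)=\chi$, and
$$c=k+1+d_2+\dots+d_s,$$
where $2\leq k\leq8$ is the number of sections of $E(4)$. This takes every value from $s+2=\lceil\chi/2\rceil$ to $4s+5\geq2\chi-3$. We fix all choices except the even integer $n$. By Proposition \ref{chain}, the manifolds $Y$ have the required homeomorphism type and unbounded $\|\SW_Y\|$. As in Theorem \ref{first}, they form infinitely many diffeomorphism types.
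\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
We use case (II) with $s=\lceil\chi/2\rceil-1$ and all $d_i=1$, taking option (A) if $\chi$ is even and option (B) if $\chi$ is odd. Then $\chi(Y)=\chi$ and $K_Y^2=s$.
\end{proof}

\end{document}
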